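\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{The ends of properly embedded $\frac12$-surfaces with finite topology in $\h^2\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a properly embedded surface in $\h^2\times\R$ with critical mean curvature $H=\frac12$ and finite topology, other than a horocylinder, has only two kinds of ends. Each end is either a vertical graph over the exterior of a disk, or it eventually stays inside every horocylinder with a certain ideal point. At most two ends are of the first kind. It follows that entire graphs and horocylinders are the only examples with one end, so there are none with one end and positive genus. No curvature, area or asymptotic hypothesis is made.
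\end{abstract}
\maketitle

\section{Introduction}

In 1988, Meeks~\cite{Me} showed that a properly embedded surface in $\R^3$ with constant mean curvature $H>0$ (an $H$-surface, for short) and finite topology cannot have exactly one end. Korevaar, Kusner and Solomon~\cite{KKS} then described all its ends, and their theory was carried over to $H>1$ in $\h^3$ in~\cite{KKMS}. These works use compact spheres as barriers, and spheres disappear at the critical value $H=1$. That case was settled by Collin, Hauswirth and Rosenberg~\cite{CHR} with the help of Bryant's holomorphic representation. They proved that every end converges to a single ideal point, and that it is asymptotic to a catenoid cousin unless the surface is a horosphere.

In $\h^2\times\R$, the analogue of Meeks' theorem is due to Nelli and Rosenberg~\cite{NR} for $H>1/\sqrt3$ and to Espinar, G\'alvez and Rosenberg~\cite{EGR} for $H>\frac12$. At the critical value $H=\frac12$ there are many properly embedded examples. The known ones with one end are the horocylinders and the entire graphs, which form an infinite-dimensional family~\cite{FM,HRS,DH}. With two ends we have rotational annuli~\cite{ST} (see~\cite{CH} for deformations) and the horizontal catenoids of Daniel and Hauswirth~\cite{DH}. Plehnert~\cite{Pl} found surfaces with genus one and $k\geq3$ ends. Castro-Infantes and Santiago~\cite{CS} showed that these are embedded, and also produced non-embedded ones with genus one and two ends.

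The general restrictions that we know of assume something about the position of the surface. For instance, it is required to lie on one side of a horocylinder~\cite{HRS} or of the rotational entire graph~\cite{NS}, or in a horizontal slab~\cite{HMR}. Here we describe the ends with no such assumption. We call an end \emph{vertical} if it is represented by a vertical graph over the exterior of a disk of $\h^2$. We call it \emph{horizontal} if there is $\xi\in\partial_\infty\h^2$ such that, for every horodisk $D$ with ideal point $\xi$, the end has a representative contained in $D\times\R$.

\begin{theorem}\label{th:ends}
Let $\Sigma\subset\h^2\times\R$ be a connected, properly embedded $\frac12$-surface with finite topology which is not a horocylinder. Then each end of $\Sigma$ is vertical or horizontal, and at most two ends are vertical.
\end{theorem}

\begin{theorem}\label{th:one}
A connected, properly embedded $\frac12$-surface in $\h^2\times\R$ with finite genus and one end is an entire vertical graph or a horocylinder.
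\end{theorem}

Both kinds of ends occur. The rotational annuli have two vertical ends. The embedded $\frac12$-surfaces of~\cite{Pl,CS} have $k\geq3$ congruent ends, so these are all horizontal by Theorem~\ref{th:ends}. Since entire graphs are classified by holomorphic quadratic differentials~\cite{FM,DH}, Theorem~\ref{th:one} completes the classification for finite genus and one end. We do not study the finer asymptotics of the ends.

Following~\cite{CHR}, we examine the trace of $\Sigma$ on a tangent horocylinder. We have no holomorphic representation, and its role is taken by a connectedness property: for all but finitely many ideal points, the non-mean-convex side of $\Sigma$ meets each solid horocylinder in a connected set. We prove this by comparing two rates. As we go deeper into the horocylinder, two components would have to move apart at a definite exponential rate. On the other hand, explicit barriers force them to move apart more slowly than any exponential rate.

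Section~\ref{sec:pre} fixes the notation and introduces the barriers. The connectedness property is obtained in Section~\ref{sec:conn}. In Section~\ref{sec:ends} we use it to count vertical tangent planes and to prove both theorems.

\section{Preliminaries}\label{sec:pre}

\subsection{Horocylinders and hyperboloids}
Given $\xi\in\partial_\infty\h^2$, we use coordinates $(x,t,z)\in\R^3$ in which the metric of $\h^2\times\R$ is
\[dt^2+e^{-2t}dx^2+dz^2\]
and the sets $\{t>s\}$ are the solid horocylinders with ideal point $\xi$. We call $t$ a \emph{depth function} for $\xi$. It is unique up to a constant. Translations in $x$ and $z$ and the dilations $(x,t,z)\mapsto(e^sx,t+s,z)$ are isometries. We put $X=xe^{-t}$ and let $(\rho,\vartheta)$ be the polar coordinates of $(X,z)$. They are invariant under dilations. The geodesic $\{\rho=0\}$ is the \emph{axis}. The polar coordinates of $(x,z)$ are denoted by $(r,\theta)$.

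If $d$ is the distance in $\h^2$ to a point, the level sets of $\pm z+2\cosh(d/2)$ are the rotational entire $\frac12$-graphs, called \emph{hyperboloids}. Their mean curvature vectors point to the sublevel sets.

From now on, $\Sigma$ is a connected, properly embedded $\frac12$-surface with finite topology. \emph{We assume that it is neither a horocylinder nor a hyperboloid}, as there is nothing to prove in those cases. Let $N$ be the unit normal in the direction of the mean curvature vector, and let $\Omega$ be the component of $(\h^2\times\R)\setminus\Sigma$ into which $N$ points. The closed set
\[U=(\h^2\times\R)\setminus\Omega\]
is a manifold with boundary $\Sigma$. Ends are represented by annuli $E\cong\mathbb S^1\times[0,\infty)$ with real analytic boundary. Writing $n=\langle N,\partial_t\rangle$ and $\nu=\langle N,\partial_z\rangle$, we have on $\Sigma$
\begin{equation}\label{eq:lap}
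|\nabla t|^2=1-n^2,\qquad \Delta t=n-n^2-\nu^2,\qquad \Delta e^{-t}=e^{-t}(1-n+\nu^2).
\end{equation}

Comparison with horocylinders, hyperboloids and vertical circular cylinders (which have $H>\frac12$) gives the following form of the maximum principle.

\begin{lemma}\label{lem:mp}
\begin{enumerate}
\item The functions $-t$, $d$ and $\pm z+2\cosh(d/2)$ have no local maximum on $\Sigma$.
\item On $U$, the function $t$ has no local maximum and $\pm z+2\cosh(d/2)$ has no local minimum.
\end{enumerate}
\end{lemma}

\subsection{Self-similar barriers}
The mean curvature of a graph $t=u(x,z)$, oriented towards increasing $t$, is given by
\[2H=\frac1W+\frac{e^{2t}u_x^2}{W^3}+e^{2t}\Big(\frac{u_x}W\Big)_x+\Big(\frac{u_z}W\Big)_z,\qquad W^2=1+e^{2t}u_x^2+u_z^2,\]
where we set $t=u$ after differentiating. Hence, for $R\geq1$ and bounded $u$ and $Du$, the graph $t=u(x/R,z/R)$ satisfies
\begin{equation}\label{eq:M}
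\begin{gathered}
R^2(2H-1)=\mathcal M[u]+O\big(R^{-2}|Du|^2(|Du|^2+|D^2u|)\big),\\
\mathcal M[u]=e^{2u}\big(u_{xx}+\tfrac12u_x^2\big)+u_{zz}-\tfrac12u_z^2.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:barrier}
There is a real analytic function $f:[0,\infty)\times\mathbb S^1\to\R$ with the following property. Let $F_\alpha=\alpha(\log\rho+f(\alpha,\vartheta))$. For all $\alpha\geq0$ and $c\in\R$, the surface $t=F_\alpha+c$ is the graph of a solution of $\mathcal M[u]=0$ on $\R^2\setminus\{0\}$.
\end{lemma}
\begin{proof}
Put $a=1+\alpha$ and $q=\sqrt{a^2X^2+z^2}/\rho\in[1,a]$. The form
\[(q-1)\frac{dX}X+(a-q)\frac{dz}z=\frac{\alpha(2+\alpha)}{\rho^2}\Big(\frac{X\,dX}{q+1}+\frac{z\,dz}{q+a}\Big)\]
is closed because $q$ depends only on $T=X/z$. It is exact because it is invariant under $X\mapsto-X$. Its value on $\rho\partial_\rho$ is $\alpha$, so it has a primitive $F_\alpha$ of the stated form.

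For fixed $(x,z)\neq0$, the $t$-derivative of $t-F_\alpha$ is $q\geq1$, so the surface is a graph $t=u(x,z)$. With $m=1/q$ we get
\[xu_x=1-m,\qquad zu_z=am-1,\qquad m^2=\frac{1+T^2}{1+a^2T^2}.\]
Along the graph, $x\partial_x\log|T|=m$ and $z\partial_z\log|T|=-am$. Therefore
\[X^2\mathcal M[u]=-(1+a^2T^2)\,Tm\frac{dm}{dT}-\frac{1-m^2}2-\frac{T^2(a^2m^2-1)}2.\]
The first term equals $1-m^2$, and each of the other two equals $-\frac12(1-m^2)$.
\end{proof}

Our first application is a variant of the half-space theorem of~\cite{HRS}.

\begin{lemma}\label{lem:deep}
The depth $t$ is unbounded above on each component $V$ of $U\cap\{t>s\}$.
\end{lemma}
\begin{proof}
Suppose that $\sup_Vt=0$, after adding a constant to $t$. The supremum is not attained, by Lemma~\ref{lem:mp}. So there is $\delta\in(0,-s)$ with $t\leq-\delta$ on $V\cap\{\rho\leq1\}$.

For small $\alpha>0$ let $\Phi=t-F_\alpha+\alpha/\rho$. Take a point with $\rho=R\geq1$, move it to depth $0$ by a dilation, and divide $x$ and $z$ by $R$. Near this point the level set of $\Phi$ is the graph of $u=u_*-\alpha/(Rr)+O(\alpha^2/R)$ in $C^2$. Here $\mathcal M[u_*]=0$ and $u_*=O(\alpha)$ in $C^2$. Thus $\mathcal M[u]=-\frac\alpha R(r^{-3}+O(\alpha))$, and the level set has $H<\frac12$ by~\eqref{eq:M}.

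It follows that $\Phi$ has no local maximum on $U\cap\{\rho>1\}$. Since $\Phi\to-\infty$ on $V$ as $\rho\to\infty$, its maximum on $\overline V\cap\{\rho\geq1\}$ is attained where $\rho=1$ or $t=s$. This maximum is at most $-\delta+C\alpha$. Letting $\alpha\to0$ gives $t\leq-\delta$ on $V$, a contradiction.
\end{proof}

\subsection{Harmonic measure}\label{sub:hm}
We need two consequences of Beurling's projection theorem, see~\cite[Section~4.5]{Ra}.
\begin{itemize}
\item[(B1)] Let $v\geq0$ be superharmonic in the unit disk. If $v\geq1$ along a path going from $\{|w|\leq\frac12\}$ to the unit circle, then $v(0)$ is larger than a universal positive constant.
\item[(B2)] Let $E=\{1\leq|\zeta|<R_E\}$ with $R_E\leq\infty$, and fix $q_0\in E$ and $R\in[1,R_E)$. Let $\Gamma\subset E$ be closed, connected and non-compact, with $q_0\in\Gamma$. Then the harmonic measure of $\{|\zeta|=R\}$ in $(E\cap\{|\zeta|>R\})\setminus\Gamma$ tends to $0$ as $|\zeta|\to R_E$, uniformly in $\Gamma$.
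\end{itemize}

\section{The non-mean-convex side inside a horocylinder}\label{sec:conn}

\subsection{Joining points of $U$}
We begin with a quantitative maximum principle at infinity.

\begin{lemma}\label{lem:two}
There is a universal $\epsilon>0$ with the following property. Let $o\in\h^2$, $\ell=\cosh\dist(\cdot,o)$ and $K\geq2$. Let $V_1,V_2$ be different components of $U\cap\{\ell<K,\ |z|<K\}$. If $(w_1,z)\in V_1$ and $(w_2,z)\in V_2$, then
\[\cosh\dist(w_1,w_2)>1+\big((K/\sigma)^\epsilon-1\big)_+^4,\qquad\text{where }\sigma=\ell(w_1)+\ell(w_2)+z^2/K.\]
\end{lemma}
\begin{proof}
Write $d=\dist(w_1,w_2)$, $c=\cosh d$ and $\ell_i=\ell(w_i)$. For $K'\leq K$ consider the convex function $\varphi(\sigma)=1+((K'/\sigma)^\epsilon-1)_+^4$, and put $Z=c-\varphi(\sigma)$. The pairs with $\sigma\leq K$ form a compact set, and $Z>0$ if $K'\leq2$. So, if the statement fails, there is $K'$ for which $Z\geq0$ on all pairs and $Z=0$ at some pair. We work at this pair.

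Put $S=\sinh d$, $\tau=\tanh(d/2)$, $\mu=-\varphi'(\sigma)$ and $\kappa=\mu\sigma/S$. If $c=1+y^4$ with $y>0$, then $\kappa=4\epsilon y(1+y)/\sqrt{2+y^4}$ and $\tau=y^2/\sqrt{2+y^4}$. For small $\epsilon$ this gives
\[\kappa=O(\epsilon\sqrt\tau),\qquad c\leq K.\]
All implicit constants in this proof are universal.

We view $\h^2$ in Minkowski space. As a function of $w_i$, the sum $c+\mu\ell_i=-\langle w_i,w_j+\mu o\rangle$ is linear, where $j\neq i$. Let $a_i$ be its value and $b_if_i$ its gradient, with $|f_i|=1$. Its Hessian is $a_i$ times the metric, and $a_i^2-b_i^2=1+2\mu\ell_j+\mu^2$.

Let $e$ be a unit vector orthogonal to $w_1$ and $w_2$. Projecting $o$ onto their span gives $\sigma\geq2\sqrt{1+\langle e,o\rangle^2}\cosh(d/2)$. Hence $\mu^2\leq\kappa^2S$, and
\begin{equation}\label{eq:ab}
a_i=c+O(\kappa S),\qquad b_i=S(1+O(\kappa)),\qquad a_i-b_i=e^{-d}+O(\kappa\tau).
\end{equation}
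Let $T_i$ be the unit vector at $w_i$ pointing away from $w_j$, so that $\langle T_1,T_2\rangle=-c$. The angle between $f_i$ and $T_i$ has sine $\mu|\langle e,o\rangle|/b_i=O(\kappa/\sqrt c)$. If $e_i\perp f_i$ is the unit tangent vector close to $e$, we obtain
\begin{equation}\label{eq:ef}
\langle e_1,e_2\rangle=1+O(\kappa^2),\qquad\langle f_1,f_2\rangle=-c+O(\kappa^2).
\end{equation}

Since $Z\geq0$, near $w_i$ the horizontal slice of $U$ lies on one side of a smooth curve through $w_i$ with normal $f_i$. So $(w_i,z)\in\Sigma$. The tangent plane there is not horizontal, for then $H>0$ would force the slice of $U$ to contain a double cone with vertex $w_i$. Thus, in normal coordinates, $U$ is locally the region where the $f_i$-coordinate is at least $h_i(e_i,z)$, for some function $h_i$. Put $s_i=\partial_zh_i$ and $W_i=\sqrt{1+s_i^2}$. At our point,
\[\partial_{e_i}h_i=0,\qquad W_i^2\,\partial_{e_i}^2h_i+\partial_z^2h_i=-W_i^3.\]

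We move the pair along $\Sigma$ in two ways: horizontally with velocities $W_ie_i$, and by raising the common height with velocities $s_if_i+\partial_z$. The first derivative of $Z$ in the latter motion gives $b_1s_1+b_2s_2=-2\mu z/K$. Adding the second derivatives in both motions, and using $\varphi''\geq0$, we get
\begin{equation}\label{eq:second}
0\leq\sum_i\big(a_i(W_i^2+s_i^2)-b_iW_i^3\big)-2W_1W_2\langle e_1,e_2\rangle-2s_1s_2\langle f_1,f_2\rangle+\frac{2\mu}K.
\end{equation}

Let $s^2=s_1^2+s_2^2$ and $W^2=W_1^2+W_2^2$. As $z^2\leq\sigma K$, the first order condition yields $s_1+s_2=O(\kappa(s+K^{-1/2}))$. Consequently,
\[(W_1-W_2)^2=O(\epsilon^2\tau W^2),\qquad c(s_1+s_2)^2=O\big(\epsilon^2(Ss^2+\tau)\big).\]
Also $\mu/K=O(\epsilon\tau)$. By~\eqref{eq:ab} and~\eqref{eq:ef}, the right-hand side of~\eqref{eq:second} equals
\[-(1-e^{-d})W^2-\sum_ib_iW_i^2(W_i-1)+O(\epsilon)(\tau W^2+Ss^2).\]
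Now $1-e^{-d}\geq\tau$ and $W_i^2(W_i-1)\geq s_i^2/2$. So this expression is negative for small $\epsilon$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:join}
There is a universal $k_0$ with the following property. Let $R\geq2$, and let $(w_1,z_1),(w_2,z_2)\in U$ satisfy $\cosh\dist(w_1,w_2)\leq R$ and $|z_1-z_2|\leq R$. Then these points are joined by a path in
\[U\cap\{\cosh\dist(\cdot,w_1)<R^{k_0},\ |z-z_1|<R^{k_0}\}.\]
\end{proposition}
\begin{proof}
We may assume $z_1=0\leq z_2$. If $z_2>0$, let $Y=z+2\cosh(\frac12\dist(\cdot,w_2))$, and consider the component of $U\cap\{z>0,\ Y<z_2+3\}$ containing $(w_2,z_2)$. By Lemma~\ref{lem:mp}(2), the minimum of $Y$ on its closure is attained at height $0$. So $(w_2,z_2)$ is joined in $U$ to a point at height $0$, by a path on which $0\leq z\leq R+1$ and $\cosh\dist(\cdot,w_1)\leq CR^3$.

Now apply Lemma~\ref{lem:two} with $o=w_1$ and $K=R^{k_0}$. For large $k_0$ its inequality fails for our two points at height $0$, so they lie in the same component.
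\end{proof}

\subsection{Slow drift from the axis}
We say that $\xi\in\partial_\infty\h^2$ is \emph{regular} if it is not the ideal point of a horizontal end. All but finitely many points are regular.

Suppose that an end contains non-contractible Jordan curves in $\{t>s\}$ for every $s$. Lemma~\ref{lem:mp}(1), applied between two such curves, shows that $t\to+\infty$ on this end. Therefore, if $\xi$ is regular and $s$ is large,
\begin{equation}\label{eq:disks}
\text{each Jordan curve in $\Sigma\cap\{t>s\}$ bounds a disk in $\Sigma$.}
\end{equation}

The crossing argument in the next proof is inspired by Serrin's proof of the Harnack inequality in the plane, see~\cite[Chapter~3]{GT}.

\begin{lemma}\label{lem:drift}
Given $A>0$, there are $T,R_0,\Lambda>0$ such that the following holds for all $L\geq T$. Assume~\eqref{eq:disks} for $s=-T$, and let $V$ be open and closed in $U\cap\{t>-T\}$. Suppose that
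\begin{itemize}
\item $V$ does not meet the tube $\{\rho\leq R_0,\ -T<t\leq L+T\}$;
\item $V$ has a point with $0\leq t\leq T$ and $\rho\leq R$.
\end{itemize}
Then $V$ has a point with $L\leq t\leq L+T$ and $\rho\leq\Lambda e^{L/A}R$.
\end{lemma}
\begin{proof}
All constants below depend only on $A$.

\emph{Step 1: a first contact.} For small $\eta>0$, to be fixed in Step~2, let
\[g(s)=\frac A\eta\log(1+e^{\eta s}),\qquad G(s,\vartheta)=g(s)+g'(s)f(g'(s),\vartheta).\]
We have $0<g'<A$, and each higher derivative of $g$ is $O(\eta g')$. So $G(\cdot,\vartheta)$ increases from $0$ to $\infty$, and $G-As$ is bounded as $s\to+\infty$.

On $\{t>-1,\ \rho>0\}$ define $J$ by $G(\log\rho-J,\vartheta)=t+1$. On $V\cap\{-1<t\leq L+T\}$, this function tends to $+\infty$ when $t\to-1$ or $\rho\to\infty$. Let $p_1$ be a point where it attains its minimum, with coordinates $t_1$ and $\rho_1\geq R_0$. Since $J(p_1)\leq\log R+C$,
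\begin{equation}\label{eq:rho1}
\rho_1\leq Ce^{t_1/A}R.
\end{equation}
If $t_1\geq L$ we are done, so we assume $t_1<L$.

In Steps 1 and 2 only, we move $p_1$ to depth $0$ by a dilation and divide $x$ and $z$ by $\rho_1$. Let $\alpha\in(0,A)$ be the value of $g'$ corresponding to $p_1$. For bounded $\log\rho$, the level set of $J$ through $p_1$ has the equation $t=F_\alpha+c+O(\eta\alpha)$ in $C^3$, with $c=O(\alpha)$. By Lemma~\ref{lem:barrier}, over the annulus $|\log r|\leq1$ it contains a graph $t=u_0(x,z)$ through $p_1$ with
\[\|u_0\|_{C^2}\leq C\alpha,\qquad\mathcal M[u_0]=O(\eta\alpha).\]
These constants are independent of small $\eta$. Consider the shell $\{|\log r|\leq1,\ |t-u_0|\leq1\}$. If $T$ is large, the minimality of $J(p_1)$ implies that $t\leq u_0$ on the part of $V$ in the shell.

\emph{Step 2: $V$ contains a loop around the axis.} Measure $\theta$ from $p_1$, and lift the shell to the rectangle $Q=\{|\log r|\leq1,\ |\theta|\leq4\pi\}$. Let $\psi$ be one of
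\[\psi_\pm=\pm\log r-\theta^2,\qquad\psi_0=\theta-20\log^2r,\]
none of which has critical points. Set $\Psi=(t-u_0)/(\alpha\delta)+e^{k\psi}$. We claim that, for suitable constants, $\Psi$ has no local maximum with value $b\geq1$ on $V$ in the interior of the lifted shell.

At such a point, $V$ would touch from below the graph of $u_0+\alpha\delta(b-e^{k\psi})$. There $1\leq b\leq e^{k\psi}$, because $t\leq u_0$. The linearization $\mathcal L$ of $\mathcal M$ at $u_0$ is uniformly elliptic with bounded coefficients. So for a large fixed $k$ we have $\mathcal L(b-e^{k\psi})\leq-1$ at that point. By~\eqref{eq:M}, the graph satisfies
\[\rho_1^2(2H-1)\leq\alpha\big(-\delta+C_k\delta^2+C\eta+C_kR_0^{-2}\big)\]
there. We choose $\delta$ small, and then $\eta$ and $1/R_0$ small. This makes $H<\frac12$, which contradicts the comparison principle and proves the claim.

Let $Y$ be the component of the lift of $V\cap\{\Psi\geq1\}$ that contains $p_1$. It is compact and semianalytic, hence path connected. It lies over $\{\psi\geq0\}$, and it misses the faces $t=u_0\pm1$ if $\delta$ is small. By the claim, it reaches a point over $\partial Q$.

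With $\psi_+$ and $\psi_-$ we obtain a path in $V$ through $p_1$ whose projection goes from $\log r=-1$ to $\log r=1$ within $|\theta|\leq1$. With $\psi_0$ we obtain a path from $p_1$ to $\theta=4\pi$. The projection of the second path meets that of the first path translated by $2\pi$. So $V$ contains a path through $p_1$ that winds once around the axis, and whose endpoints have the same $(x,z)$ and are at distance at most $2$.

We return to the original coordinates. Proposition~\ref{prop:join} joins these endpoints in $U$ by a path of bounded diameter. If $T$ and $R_0$ are large, this path lies in $V$ and does not change the winding number. We have found a loop $\gamma\subset V$ through $p_1$ that links the axis, and on which $|t-t_1|<C_1$ and $\rho<C_1\rho_1$. We take $T>C_1+1$.

\emph{Step 3: contracting the loop.} Let $d$ be the distance in $\h^2$ to the point with $x=0$ and $t=t_1+\log\rho_1$. Then
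\[\cosh d=\cosh(t-t_1-\log\rho_1)+\frac{X^2e^{t-t_1}}{2\rho_1}.\]
Hence, for suitable $C_2$ and $C_3$, the open topological ball
\[\mathcal K=\{t>t_1-C_1,\quad\cosh d<C_2\rho_1,\quad|z|+2\cosh(d/2)<C_3\rho_1\}\]
contains $\gamma$, and $\rho\leq C\rho_1$ on $\mathcal K$.

A Jordan curve in $\Sigma\cap\mathcal K$ bounds a disk in $\Sigma$, and this disk lies in $\mathcal K$ by Lemma~\ref{lem:mp}(1). So the components of $\Sigma\cap\mathcal K$ are simply connected. By van Kampen's theorem, so are those of $U\cap\mathcal K$. The component containing $\gamma$ is part of $V$ and must therefore meet the axis. It can only do so at depth greater than $L+T$. It also contains $p_1$, so it has a point at depth $L$. We conclude by~\eqref{eq:rho1}.
\end{proof}

\subsection{Connectedness}

\begin{theorem}\label{th:conn}
Let $B=\{t>s\}$ be a solid horocylinder whose ideal point is regular. Then $U\cap B$ is connected. Moreover, each component of $\Omega\cap B$ has connected boundary in $B$.
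\end{theorem}
\begin{proof}
Suppose that $V_1$ and $V_2$ are different components of $U\cap B$. By Lemma~\ref{lem:deep}, both have points at every depth greater than $s$. Take the constants of Lemma~\ref{lem:drift} for $A=8k_0$, and put $t_j=t_0+jL$, with $L$ and then $t_0$ to be chosen.

Assume that we have points $p_i\in V_i$ with depths in $[t_j,t_j+T]$. Set
\[R_j=2+e^{-t_j}|x(p_1)-x(p_2)|+|z(p_1)-z(p_2)|.\]
Place the axis through $p_1$ and measure depth from $t_j$. The tube in Lemma~\ref{lem:drift} contains $p_1$, and its diameter is independent of $t_j$. So, if $t_0$ is large, Proposition~\ref{prop:join} shows that $V_2$ misses the tube. For large $t_0$ we also have~\eqref{eq:disks}. Thus the lemma applies to $V_2$, and likewise to $V_1$ with the axis through $p_2$.

We obtain new points with depths in $[t_{j+1},t_{j+1}+T]$ and with $R_{j+1}\leq\Lambda'e^{L/A}R_j$, where $\Lambda'$ is independent of $L$. Choose $L\geq T$ with $\Lambda'\leq e^{L/A}$. Then $R_j\leq Ce^{2t_j/A}$ for all $j$.

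Apply Proposition~\ref{prop:join} with $R=CR_j^2$. The $j$-th pair is joined in $U$ by a path whose depth stays within $t_j/2+C$ of $t_j$. For large $j$ this path lies in $B$, a contradiction.

Finally, a component of $\Sigma\cap B$ divides $B$ into two parts. The interior of $U\cap B$ is connected, so it lies in one of them, and then so do all the other components of $\Sigma\cap B$. The other part is therefore a component of $\Omega\cap B$.
\end{proof}

\section{Classification of the ends}\label{sec:ends}

\subsection{Vertical tangent planes}
We call $p\in\Sigma$ a \emph{$\xi$-point} if $N(p)=\partial_t$ for a depth function $t$ of $\xi$. Every point with $\nu=0$ is a $\xi$-point for exactly one $\xi$.

Near a $\xi$-point, $\Sigma$ is a graph $t=u(x,z)$, and $u-t(p)$ is a non-zero solution of a linear elliptic equation. Its leading term is a harmonic polynomial of degree at least $2$. So there are at least four sectors at $p$, in which $t-t(p)$ has alternating signs. Also, $p$ is an isolated critical point of $t$ with non-zero index. It follows that
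\begin{equation}\label{eq:stable}
\text{any neighborhood of a $\xi$-point contains $\xi'$-points for all $\xi'$ close to $\xi$.}
\end{equation}

The following count is in the spirit of Rad\'o's lemma and of~\cite[Section~3]{CHR}.

\begin{proposition}\label{prop:count}
\begin{enumerate}
\item Let $\xi$ be regular and let $p$ be a $\xi$-point. There is a Jordan curve $\gamma_p\subset\Sigma$ through $p$ with $t>t(p)$ on $\gamma_p\setminus\{p\}$. On each side of $\gamma_p$ there are points with $t<t(p)$ arbitrarily close to $p$.
\item For every $\xi\in\partial_\infty\h^2$, the number of $\xi$-points is at most $\dim H_1(\Sigma;\mathbb Z_2)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $B=\{t>t(p)\}$. Near $p$, the set $\Omega\cap B=\{t>\max(u,t(p))\}$ is connected and is adjacent to all the sectors lying in $B$. By Theorem~\ref{th:conn}, two of these sectors can be joined in $\Sigma\cap B$. This gives $\gamma_p$.

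By~\eqref{eq:stable}, it suffices to prove (2) for regular $\xi$. Suppose that a non-trivial sum of curves $\gamma_p$ bounds a compact region modulo $2$. Among the points involved, take $p$ with the least depth. The region contains one side of $\gamma_p$ near $p$, so it has points with $t<t(p)$. On its boundary $t\geq t(p)$, which contradicts Lemma~\ref{lem:mp}(1). Thus the curves $\gamma_p$ are independent in homology.
\end{proof}

\subsection{Ends contained in a solid horocylinder}

\begin{proposition}\label{prop:hor}
If a depth function $t$ is bounded below on an end $E$, then $t\to+\infty$ on $E$.
\end{proposition}
\begin{proof}
Otherwise we may assume that $\liminf t=0$ at infinity and that $t\geq-1$ on $E$. Outside a compact set, $E$ bounds an open set into which $N$ points. Hence, along any line parallel to $\partial_t$ with $r$ large, the sign of $n$ alternates at the transverse intersections with $E$.

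We first show that
\begin{equation}\label{eq:excess}
\int_{E\cap\{t\leq3\}}(1-n)<\infty.
\end{equation}
Let $\phi=(e^{-t}-\varepsilon r^2-e^{-4})_+$. On its support in $E$ we have $-1\leq t\leq4$ and $\varepsilon r^2\leq e$, and also $|\Delta x|+|\Delta z|\leq C\sqrt{1-n}$. So~\eqref{eq:lap} gives $\Delta\phi\geq c(1-n)-C\varepsilon$ where $\phi>0$, for some $c>0$. Multiplying by $\phi$ and integrating by parts,
\[\int_E\phi(1-n)\leq C+C\varepsilon\int_E\phi.\]
The form $ne^t\,dA$ is the signed area element of the projection to the $(x,z)$-plane. Since the signs alternate and $\phi e^{-t}$ is bounded and monotone in $t$, we have $\int_E\phi n\leq C/\varepsilon$. Adding both inequalities gives $\int_E\phi\leq C/\varepsilon$ for small $\varepsilon$. Letting $\varepsilon\to0$ in the first one proves~\eqref{eq:excess}.

By~\eqref{eq:excess} and the alternation of signs, the area of $E$ in a ball of small radius $s$, centered at $q\in E\cap\{t\leq2\}$, is at most $(1+Cs)\pi s^2+o(1)$ as $q$ diverges. Allard's theorem~\cite{Al} and elliptic estimates bound the curvature of $E$ near $q$. Using~\eqref{eq:excess} again, $n(q)\to1$.

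Therefore, for large $r$, each line parallel to $\partial_t$ meets $E\cap\{t<2\}$ at most once. Let $u(x,z)$ be the depth of the intersection, and put $u=2$ if there is none. This function is Lipschitz and has finite Dirichlet integral. So its oscillation tends to $0$ along a divergent sequence of circles $r=r_j$.

Fix a regular value $a\in(\frac12,1)$ of $t|_E$. We claim that $E\cap\{t=a\}$ is compact.
\begin{itemize}
\item If it had an unbounded component, then $u>\frac14$ on the circles $r=r_j$ for large $j$. By Lemma~\ref{lem:mp}(1) the same holds between them, contrary to $\liminf t=0$.
\item It has only finitely many non-contractible components, because $t\geq a$ between any two of them.
\item Suppose that a far component bounds a disk $D\subset E$. Then $D\subset\{t\geq a\}$, and together with a disk in $\{t=a\}$ it encloses a compact region. By Lemma~\ref{lem:mp}(2), applied at the deepest point of $D$, the normal $N$ points into this region. As $n$ is close to $1$ along $\partial D$, it follows that $u<a$ just inside the plane curve $\partial D$. The adjacent component of $E\cap\{t<a\}$ projects inside this curve. So it is relatively compact, and it meets $\partial E$ by Lemma~\ref{lem:mp}(1). There are only finitely many such components, so $\partial D$ cannot be arbitrarily far.
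\end{itemize}
This proves the claim. Hence $u<a$ for large $r$, and the end is a bounded graph over an exterior domain of the $(x,z)$-plane. Complete it by a compact piece to a graph $P$ over the whole plane.

By Lemma~\ref{lem:deep}, $U$ has arbitrarily deep interior points. A sufficiently deep one lies in a solid horocylinder $B'$ which misses the compact piece, and whose ideal point is regular and different from that of $t$. The depth $t$ is unbounded below on $B'$, so $B'$ crosses $P$. Thus the interior of $U\cap B'$ misses $P$ and has points on both sides of it. This contradicts Theorem~\ref{th:conn}.
\end{proof}

\subsection{The remaining ends}
In this subsection, $E$ is an end on which \emph{every depth function is unbounded below}. We fix $o\in\h^2$.

\begin{lemma}\label{lem:bounded}
\begin{enumerate}
\item Let $p_k\in E$ be a divergent sequence of $\xi_k$-points, with $\xi_k$ regular. Let $t_k$ be the depth function for $\xi_k$ with $t_k(p_k)=0$. Then $t_k(o)$ is bounded.
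\item The second fundamental form of $E$ is bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Follow $\gamma_{p_k}$ from $p_k$ in both directions until it closes up or reaches $\partial E$. The resulting curve cuts off a compact domain $D_k\subset E$, which contains points with $t_k<0$. By Lemma~\ref{lem:mp}(1), the minimum of $t_k$ on $D_k$ is attained on $\partial E$. So $t_k(o)$ is bounded above.

If $t_k(o)\to-\infty$ along a subsequence, then $\gamma_{p_k}$ leaves every compact set and the domains $D_k$ exhaust $E$. We have $t_k-t_k(o)\geq-C$ on $D_k$. A limit of these functions is a depth function bounded below on $E$, a contradiction.

(2) Otherwise, rescaling at suitable divergent points $q_k=(w_k,z_k)$ produces a complete non-flat minimal surface in $\R^3$. Its Gauss map is open, and meets the equator by Osserman's theorem~\cite{Os}. So it takes some equatorial value at a non-critical point. Hence there are arcs $I_k\subset\partial_\infty\h^2$, whose visual angles from $w_k$ are bounded below, such that $E$ has a $\xi$-point near $q_k$ for each $\xi\in I_k$.

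If a subsequence of $w_k$ is bounded, some $\xi$ belongs to infinitely many $I_k$. This contradicts Proposition~\ref{prop:count}(2). If $w_k$ diverges, choose a regular $\xi_k\in I_k$ whose direction at $w_k$ makes an angle bounded below with the direction of $o$. Then $t_k(o)\to-\infty$, which contradicts (1).
\end{proof}

Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,-\frac14]$ and $\chi=0$ on $[0,\infty)$. Item (1) below is the one-sided regular neighborhood property, compare~\cite{MT}.

\begin{lemma}\label{lem:slab}
There are $c_0,C_0>0$ such that, for every depth function $t$ and every $\delta\in(0,\frac14]$, the following hold.
\begin{enumerate}
\item We have $\exp_q(sv)\in\Omega$ whenever $q\in E$, $0<s\leq c_0$, $|v|\leq2$ and $\langle v,N(q)\rangle\geq\frac12$.
\item The surface $E\cap\{|t|\leq\delta\}$ is parabolic.
\item On $E\cap\{|t|\leq\delta,\ n\geq-\frac12\}$ we have $|\Delta t|\leq2|\nabla t|^2$. If $\beta=C_0(\delta^2-t^2)$, then $\beta\pm t$ and $\beta+\chi(n)$ are superharmonic there.
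\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bounded}(2), a disk of $\Sigma$ of fixed radius around $q$ is a graph with uniform bounds. Push it towards $N$ by multiples of a fixed small bump function, so that its mean curvature stays positive. At a first contact with the rest of $\Sigma$, the normal $N$ would point back into the swept region. The comparison principle excludes this, which proves (1).

By (1), different sheets of $E$ with almost equal normals stay a definite distance apart. So the area of $E$ in unit balls is bounded, and the area of $E\cap\{|t|\leq\delta,\ r\leq R\}$ is $O(R^2)$. This gives (2).

The bound for $\Delta t$ follows from~\eqref{eq:lap}, and it implies $\Delta t^2\geq|\nabla t|^2$. Finally, $\Delta\chi(n)$ is bounded, and it vanishes unless $|\nabla t|^2\geq\frac{15}{16}$. So (3) holds for large $C_0$.
\end{proof}

\begin{proposition}\label{prop:nu}
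The angle function $\nu$ has no zeros outside a compact subset of $E$.
\end{proposition}
\begin{proof}
Otherwise, by~\eqref{eq:stable}, there are $p_k$ and $t_k$ as in Lemma~\ref{lem:bounded}(1). We may assume that $t_k$ converges to a depth function $t_\infty$, and that $t_\infty$ is not constant on $\partial E$. We will show that, near $p_k$, the function $t_k$ is so close to a harmonic function without critical points that $p_k$ cannot be critical. Identify $E$ conformally with $\{1\leq|\zeta|<R_E\}\subset\widehat{\mathbb C}$.

\emph{Step 1: choice of a level.} Take $m\geq2$ with $|t_k|\leq m$ on $\partial E$, and $q_0\in E$ with $t_\infty(q_0)<-m-2$. For large $k$, let $\Gamma_k$ be the component of $E\cap\{t_k\leq-m-1\}$ containing $q_0$. By Lemma~\ref{lem:mp}(1) it is not compact.

Let $|a|\leq1$, and let $D$ be a relatively compact component of $E\cap\{t_k<a\}$. Then $D$ misses $\Gamma_k$. Since $e^{-t_k}$ is subharmonic, (B2) yields
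\begin{equation}\label{eq:decay}
t_k\geq a-o(1)\quad\text{on $D$, as $|\zeta|\to R_E$,}
\end{equation}
uniformly in $k$, $a$ and $D$.

For each local minimum $q$ of $t_k|_{\partial E}$, consider the infimum of those $a$ for which $q$ lies in an unbounded component of $E\cap\{t_k<a\}$. By analyticity, the number of these thresholds is bounded in $k$. After taking a subsequence, they accumulate only at a finite set. Choose a small $\delta>0$ such that $-\delta$ is not in this set and $\pm\delta$ are regular values of all the $t_k|_\Sigma$.

Each compact component of $E\cap\{t_k\leq-\delta\}$ contains one of these local minima. So there is $\varepsilon>0$ such that, for large $k$, each such component lies in a relatively compact component of $E\cap\{t_k<-\delta+\varepsilon\}$. By~\eqref{eq:decay}, all of them lie in $\{|\zeta|<R_1\}$, for some $R_1<R_E$ independent of $k$. We also take $R_1>|\zeta(q_0)|$.

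From now on we write $t=t_k$ and $p=p_k$, with $k$ large. The constants $C$ do not depend on $k$ or $\delta$.

\emph{Step 2: a ring domain.} Let $S$ be the component containing $p$ of
\[\{R_1<|\zeta|<R_2,\quad|t|<\delta,\quad n>-\tfrac12\}.\]
Let $\omega$ be the harmonic measure in $S$ of $\partial'S=\partial S\cap\{|t|<\delta\}$. For large $k$, and then for $R_2$ close to $R_E$,
\begin{equation}\label{eq:omega}
\omega(p)\leq C\delta^2.
\end{equation}
Indeed, the part where $n=-\frac12$ is controlled by $\beta+\chi(n)$, the part where $|\zeta|=R_1$ by (B2), and the part where $|\zeta|=R_2$ by parabolicity.

Push $\overline S$ along $N+\partial_t$ for a small fixed time. By Lemma~\ref{lem:slab}(1), the image is a connected subset of $\Omega\cap\{t>\delta\}$, provided $\delta$ is small. The segments issuing from points of $\partial S\cap\{t=\delta\}$ also lie in $\Omega\cap\{t>\delta\}$. By Theorem~\ref{th:conn}, all these points belong to the closure of a single component of $\Sigma\cap\{t>\delta\}$.

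Take a non-degenerate continuum in this closure that contains them. Intersect it with $E$, and add the radii joining its points on $|\zeta|=1$ to $\zeta=0$. We get a continuum $K_+\subset\widehat{\mathbb C}$ containing $\partial S\cap\{t=\delta\}$. If the latter set is empty, take $K_+=\{|\zeta|\leq\frac12\}$.

Let $K_-$ be the union of the non-compact components of $E\cap\{t\leq-\delta\}$ with $\{|\zeta|\geq R_3\}$, where $R_3\in(R_2,R_E)$ is so large that $K_-\cap K_+=\emptyset$. This is a continuum. It contains $q_0$ and, by Step~1, all points with $t\leq-\delta$ and $|\zeta|\geq R_1$.

Let $\mathcal A$ be the component of $\widehat{\mathbb C}\setminus(K_+\cup K_-)$ containing $S$. Let $h$ be the harmonic function on $\mathcal A$ with boundary values $\pm\delta$ on $K_\pm$. Then $h=t$ on $\partial S\setminus\partial'S$, and Lemma~\ref{lem:slab}(3) gives
\begin{equation}\label{eq:th}
|t-h|\leq\beta+2\delta\omega\quad\text{on }S.
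\end{equation}
In particular $|h(p)|\leq C\delta^2$. So $\partial\mathcal A$ meets both continua, and $\mathcal A$ is doubly connected.

Let $\varphi:\mathbb D\to\mathcal A$ be the universal covering with $\varphi(0)=p$. Then $h\circ\varphi$ is the imaginary part of a conformal map onto the strip $\{|\mathrm{Im}|<\delta\}$. Hence, for small $\delta$,
\begin{equation}\label{eq:gradh}
|\nabla(h\circ\varphi)(0)|=\frac{4\delta}\pi\cos\frac{\pi h(p)}{2\delta}\geq\delta.
\end{equation}

\emph{Step 3: $\varphi(\{|w|\leq\frac12\})\subset S$.} Define $v=\min(1,\omega+\beta+\chi(n))$ on $S$, and $v=1$ on $\mathcal A\setminus S$. This function is superharmonic on $\mathcal A$, and $v(p)\leq C\delta^2$ by~\eqref{eq:omega}.

Each point of $\mathcal A\cap\partial S\subset\partial'S$ can be joined to $\partial\mathcal A$ by a path on which $v=1$. If $|\zeta|=R_1$ or $|\zeta|=R_2$ at that point, we use that the disks $\{|\zeta|\leq R_1\}$ and $\{|\zeta|\geq R_2\}$ miss $S$ and meet $K_-$. If $n=-\frac12$, we follow $-\nabla t$. By the curvature bound, we reach $t=-\delta$ or one of these two disks within length $3\delta$, and $n\leq-\frac14$ along the way.

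By (B1), for small $\delta$ no such point lies in $\varphi(\{|w|\leq\frac12\})$.

\emph{Step 4: conclusion.} We pull all functions back by $\varphi$. Harnack's inequality, \eqref{eq:omega} and~\eqref{eq:th} give $|t-h|\leq C\delta^2$ for $|w|\leq\frac14$. For $|w|\leq\frac12$ we have $|t|\leq\delta$ and $|\Delta t|\leq2|\nabla t|^2$. Heinz's interior gradient estimate~\cite{He} then gives $|\nabla t|\leq C\delta$, and so $|\Delta(t-h)|\leq C\delta^2$, for $|w|\leq\frac14$.

Therefore $|\nabla(t-h)(0)|\leq C\delta^2$. But $\nabla t(0)=0$, and this contradicts~\eqref{eq:gradh} if $\delta$ was chosen small enough.
\end{proof}

\begin{proposition}\label{prop:vert}
The end $E$ is vertical. If $\nu>0$ (resp.\ $\nu<0$) on it, then outside a vertical cylinder each of its points is the highest (resp.\ lowest) point of $\Sigma$ on its vertical line.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:nu} and a reflection, we may assume that $\nu>0$ on $E$. Let $D\subset\h^2$ be a closed disk whose interior contains the projection of $\partial E$.

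A point $q\in E$ outside $D\times\R$ lies in a solid horocylinder $B$ which misses $D\times\R$ and has a regular ideal point. The component of $\Sigma\cap B$ through $q$ is part of $E$. It separates $B$ and has $\nu>0$, so the vertical line through $q$ crosses it only once. By Theorem~\ref{th:conn}, the ray above $q$ lies in $\Omega$. This proves the second assertion.

It also shows that $E\setminus(D\times\R)$ is a graph over an open set $\mathcal O\subset\h^2\setminus D$. This set is not empty, because depth functions are unbounded on $E$. It remains to prove that $\mathcal O=\h^2\setminus D$.

Otherwise there is an open disk $D'\subset\mathcal O$ with a boundary point $w_0\notin\mathcal O\cup D$. We start as in~\cite{HRS}. Along the radius ending at $w_0$, the height of the graph diverges. Translate the corresponding points of $E$ to height $0$. By Lemma~\ref{lem:bounded}(2), the translated pointed surfaces subconverge to complete $\frac12$-surfaces with $\nu\geq0$.

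Each limit is vertical at its base point, since $w_0\notin\mathcal O$. As $\nu$ is a Jacobi function, it vanishes identically, and the limit is a horocylinder. Its horocycle cannot enter $D'$, where the height of $E$ is locally bounded, so it is tangent to $\partial D'$ at $w_0$. There are only two such horocycles, and by continuity the limit is unique. Write it as $\{t=0\}$.

Thus, for each compact interval $I$, the end contains a graph $P_I$ given by $t=u(x,z)$, with $x\in I$ and $z$ in a half-line, and $u\to0$ in $C^1$ as $|z|\to\infty$. Since $\nu\neq0$, we have $u_z\neq0$, so $u$ has a constant sign $\varsigma=\pm1$.

Choose $I$ so long that $x$ lies in its interior on all of $D$. Choose $\delta$ so small that the projection of $P_I$ covers $\{x\in I,\ 0<\varsigma t\leq\delta\}$. Let $E_0$ be the component of $E\cap\{0<\varsigma t<\delta\}$ containing the corresponding part of $P_I$.

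Over the two segments $\{x\in\partial I,\ 0<\varsigma t\leq\delta\}$, the only points of $E$ are those of $P_I$. So $E_0\cap\{x\in I\}\subset P_I$, and $\overline{E_0}$ misses $\partial E$. Nor does $\overline{E_0}$ contain a point with $t=0$. Such a point would project to $\mathcal O$, and the height of $E$ would be bounded over a neighborhood of its projection. This is incompatible with the existence of $P_{I'}$ for a longer interval $I'$.

Hence $\varsigma t=\delta$ on $\partial E_0$. On $E_0\cap\{n>-\frac12\}$, the bounded function
\[\delta-\varsigma t-\beta-\delta(\beta+\chi(n))\]
is subharmonic and has non-positive boundary values. By Lemma~\ref{lem:slab}(2), it is non-positive. Along $P_I$ we have $t\to0$ and $n\to1$, so $\delta\leq2C_0\delta^2$. This fails for small $\delta$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{th:ends}]
An end on which some depth function is bounded below is horizontal, by Proposition~\ref{prop:hor}. Any other end is vertical, by Proposition~\ref{prop:vert}. The same proposition shows that there is at most one vertical end with $\nu>0$ and at most one with $\nu<0$.
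\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:one}]
If the end were horizontal, a depth function would attain its minimum on $\Sigma$, contrary to Lemma~\ref{lem:mp}(1). So the end is vertical, say with $\nu>0$. There is then a closed disk $D$ such that $\Sigma\cap(D\times\R)$ is compact and the rest of $\Sigma$ is a graph over $\h^2\setminus D$.

For large $s$, the vertical translate $\overline\Omega+s$ lies in $\Omega$. Decrease $s$. A first contact at some $s>0$ would take place over $D$, at a point where the mean curvature vectors agree. The maximum principle would give $\Sigma+s=\Sigma$, which is impossible. Hence each vertical line meets $\Sigma$ exactly once, and $\nu\geq0$. The Jacobi function $\nu$ is not identically zero, so it is positive, and $\Sigma$ is an entire graph.
\end{proof}

\end{document}
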